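\documentclass[conference,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\Qss}{Q_{\mathrm{ss}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{Bipartite entanglement of noisy stabilizer states near the no-cloning point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coherent information of a stabilizer state under Pauli noise is fixed by a difference of two syndrome entropies. This formula evaluates one state at a time, and leaves open how robust the best state can be. We bound it for all states at once. If Bob's $n$ qubits are depolarized with error probability $p$, the coherent information is at most $n\exp[-(c-o(1))/\sqrt{1-4p}]$ as $p$ increases to $1/4$, where $c=3\sqrt6\,\pi^2/28$. The earlier bounds known to us vanish only linearly at this point. Our bound also covers non-stabilizer states, and hence the quantum capacity of the depolarizing channel. It remains valid when Bob is sent extra registers that are each lost with probability one half. In that setting we show that the order of the exponent is optimal.
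\end{abstract}

\section{Introduction}
A quantum network has to distribute entangled states through noisy links, so it matters how much entanglement a well-chosen state can retain. Goodenough, Sajjad, Kaur, Guha and Towsley~\cite{GSKGT} studied this question for stabilizer states. They expressed the coherent information across a bipartition through two syndrome entropies. They also pointed out that the best state is hard to find, and that bounds are delicate because the two entropies are subtracted. In this work we bound that difference for states of every size.

Consider depolarizing noise with error probability $p$ on Bob's $n$ qubits. For weak noise, Bell pairs are optimal. This holds among stabilizer states for $p\le0.146$~\cite{LH}, and among all states for $p\le 0.0444$~\cite{BLL}. For strong noise they are not optimal. Their coherent information is negative beyond $p\approx0.1893$, while positive values have been reported for other states at $p\approx0.2029$~\cite{choir} and at $p\approx0.2214$ (see the account of work by Yu and Goel in~\cite{BLL}).

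In the other direction, no-cloning gives the upper bound $n(1-4p)$ for $p\le1/4$~\cite{Bruss,Cerf,SSW}. Degradable extensions and decompositions improve on it~\cite{SS,LDS,KFG}, and there is a separate converse for stabilizer codes~\cite{MGP}. To our knowledge, none of these bounds vanishes faster than linearly in
\[
\delta=1-4p .
\]
We show that the true decay is faster than every power of $\delta$.

\begin{theorem}\label{thm:inf1}
(Informal) If Bob's $n$ qubits of a stabilizer state are depolarized, then
\begin{equation}\label{eq:headline}
\hat S(\rho_B)-\hat S(\rho_{AB})\le n\exp\Big(-\frac{c-o(1)}{\sqrt\delta}\Big),\qquad c=\frac{3\sqrt6\,\pi^2}{28}\approx2.59 .
\end{equation}
The $o(1)$ term depends only on $\delta$ and vanishes as $\delta\downarrow0$. The same bound holds for arbitrary states.
\end{theorem}

We also give a closed form for finite $\delta$. It yields $0.0052$ bits per qubit at $p=0.24$ and $2.3\times10^{-8}$ at $p=0.249$, where no-cloning yields $0.04$ and $0.004$.

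The bound is unaffected if Bob is sent further registers that are each lost with probability $1/2$. With such registers, only the constant $c$ can be improved.

\begin{theorem}\label{thm:inf2}
(Informal) For every small $\delta>0$, there is a state with one depolarized qubit and two lossy registers on Bob's side whose coherent information is at least $\exp(-O(1/\sqrt\delta))$. No stabilizer state has positive coherent information under the same noise.
\end{theorem}

Our starting point is an idea of Zhu and Wang~\cite{ZW}, developed further by Hirche~\cite{Hirche}. They show that the coherent information cannot be positive if the environment has a Hermitian, unbiased estimator for each of Bob's observables, with no larger variance, even in the presence of a reference. We use a polynomial family of \emph{non-Hermitian} estimators instead, in the spirit of Stein interpolation~\cite{Stein}. The variance condition then fails only at large Fourier frequencies, which carry exponentially little weight in the relative entropy.

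Theorem~\ref{thm:inf2} implies that the capacity with symmetric side channels~\cite{SSW} is positive for all $p<1/4$. Positivity of this capacity has also been studied by perturbative Fisher-information methods in~\cite{SSFI}. We have not compared the constructions in detail, and we claim no priority for positivity. What we need here is the rate.

\section{Preliminaries}
Alice holds $A$ and Bob holds $B$. We write $\hat S$ for the von Neumann entropy and $I(\cdot\,;\cdot)$ for the mutual information, both in bits. The relative entropy $D$ is in nats. All systems are finite-dimensional, and $|Z|^2=Z^\dagger Z$.

Let $P_0,\dots,P_3$ be the Pauli matrices, with $P_0=I$. The depolarizing channel on a qubit $C$ is $\cD(\cdot)=\lambda(\cdot)+(1-\lambda)\Tr(\cdot)I/2$. Its error probability is $p=3(1-\lambda)/4$, so $\delta=3\lambda-2$. We assume $2/3<\lambda<1$ and use the isometry
\[
V=\sum_{a=0}^3\sqrt{p_a}\,P_a\otimes\ket a_E,\qquad p_0=\frac{1+3\lambda}4,\qquad p_1=p_2=p_3=\frac{1-\lambda}4 .
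\]
The channel to the environment $E$ is $\cD^c$. We will often need
\begin{equation}\label{eq:K}
K=\frac{3\lambda^2}{1-\lambda}=4p_0+1+\delta\,\frac{1+2\lambda}{1-\lambda}.
\end{equation}

\subsection{Syndrome entropies}
Let $\overline H$ be the stabilizer group of a state, with phases ignored. As in~\cite{GSKGT}, the deletion $\overline H\backslash T$ removes the entries on $T$ from all elements. The contraction $\overline H/T$ does so only for the elements that act trivially on $T$, and discards the others. Let $S(\mathbf s_{H'})$ be the entropy of the coset of a group $H'$ that contains the error. Suppose that Alice's $k$ qubits are maximally entangled with Bob's $n$ qubits, and that Bob's qubits are then depolarized. By~\cite{GSKGT},
\begin{equation}\label{eq:source}
\hat S(\rho_B)-\hat S(\rho_{AB})=k+S(\mathbf s_{\overline H\backslash A})-S(\mathbf s_{\overline H/A}).
\end{equation}
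For one Bell pair this is the hashing value $I_1=1+\sum_ap_a\log_2p_a$.

Ref.~\cite{GSKGT} also treats equal noise on Alice's qubits. That case is settled at high noise by the known additivity of the reverse coherent information~\cite{DJKR}. With $E_i'$ the environment of Alice's $i$th qubit, it gives $-\hat S(A|B)\le\sum_i\hat S(A_i|E'_i)\le kI_1$. The difficult case is therefore~\eqref{eq:source}, although our results allow any noise on $A$.

\subsection{Reduction to a single qubit}
Define
\begin{equation}\label{eq:Qss}
\Qss(\lambda)=\sup_{\rho_{AFC}}\tfrac12\big[I(A;BF)-I(A;EF)\big],
\end{equation}
where $V$ maps the qubit $C$ to $BE$, and $A,F$ are arbitrary. This is the capacity with symmetric side channels of Smith, Smolin and Winter~\cite{SSW}. We call a register \emph{lossy} if it reaches Bob with probability $1/2$, independently of everything else, and Bob knows whether it did. The following reduction is standard~\cite{SSW}.

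\begin{lemma}\label{lem:reduce}
Suppose that Bob's share of an arbitrary state consists of $n$ depolarized qubits and any number of lossy registers. Then the coherent information is at most $n\Qss(\lambda)$.
\end{lemma}
\begin{proof}
Let $T$ be the set of registers that arrive. Weak monotonicity gives
\[
-\hat S(A|B^nT)\le\tfrac12\big[I(A;B^nT)-I(A;E^nT^c)\big].
\]
We average over $T$. Since $T$ and $T^c$ have the same distribution, we may replace $T^c$ by $T$. The right side then telescopes to $\sum_i\frac12[I(A;B_iF_i)-I(A;E_iF_i)]$, with $F_i=B_1\cdots B_{i-1}E_{i+1}\cdots E_nT$.
\end{proof}

\subsection{Estimating Bob's Paulis from the environment}
For $j=1,2,3$ let $J_j=-i\sum_{a,b=1}^3\epsilon_{jab}\ket a\bra b$. Given $\alpha,\alpha'\in\mathbb C$, define operators on $E$ by
\[
T_j(\alpha,\alpha')=\frac{u\ket0\bra j+u'\ket j\bra0}{\sqrt{p_0}}+\frac{v}{\sqrt{p_1}}J_j,
\]
where
\[
u=\frac{p_0(\lambda-4p_1\alpha)}{\sqrt{p_1}},\qquad u'=\frac{p_0(\lambda-4p_1\alpha')}{\sqrt{p_1}},\qquad u+u'+2v=\frac\lambda{\sqrt{p_1}} .
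\]
Note that $T_j(\alpha,\alpha')^\dagger=T_j(\overline{\alpha'},\overline\alpha)$. Put
\begin{equation}\label{eq:W}
\beta=K-p_0(\alpha+3\alpha'),\qquad W(\alpha,\alpha')=\max\big\{0,\ 4p_0(|\alpha|^2-1),\ |\beta|^2-1\big\}.
\end{equation}
The next lemma says that $T_j$ is an unbiased estimator of Bob's $P_j$, and that $W$ bounds its excess variance.

\begin{lemma}\label{lem:est}
We have $V^\dagger T_jV=\lambda P_j=V^\dagger P_jV$ and $V^\dagger T_j^\dagger T_lV=g_{jl}P_jP_l$. The $3\times3$ matrix $g$ has the eigenvalues
\begin{equation}\label{eq:g}
g_1=3\lambda^2+4p_0(1-\lambda)|\alpha|^2,\qquad g_2=(1-\lambda)|\beta|^2
\end{equation}
on $(1,1,1)$ and on its orthogonal complement, respectively. The corresponding matrix $g^B$ for Bob's $P_j$ is obtained by setting $|\alpha|=|\beta|=1$. Consequently, for every input state $\rho_{RC}$ and all operators $Z_j$ on $R$,
\begin{equation}\label{eq:excess}
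\Tr\rho_{RE}\Big|\sum_jZ_j\otimes T_j\Big|^2-\Tr\rho_{RB}\Big|\sum_jZ_j\otimes P_j\Big|^2\le(1-\lambda)W(\alpha,\alpha')\sum_j\Tr\rho_R|Z_j|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Pauli multiplication gives $T_jV=\sum_at_j(a)P_aP_j\otimes\ket a$. Here $t_j(0)=u\sqrt{p_1/p_0}$, $t_j(j)=u'$, and the other two entries equal $v$. Hence $V^\dagger T_jV=\sqrt{p_1}(u+u'+2v)P_j=\lambda P_j$, and $g$ is the Gram matrix of $t_1,t_2,t_3$. Its eigenvalues are $3|u|^2p_1/p_0+|u'+2v|^2$ and $|u'-v|^2$. From $p_0+3p_1=1$ and $p_0-p_1=\lambda$ we get
\[
u'+2v=\sqrt{p_1}(3\lambda+4p_0\alpha),\qquad u'-v=2\sqrt{p_1}\,\beta .
\]
Substitution gives~\eqref{eq:g}, since the terms linear in $\alpha$ cancel.

The matrix $g^B$ has diagonal entries $1$ and off-diagonal entries $\lambda$. Its eigenvalues are $1+2\lambda=3\lambda^2+4p_0(1-\lambda)$ and $1-\lambda$. Thus $g-g^B\le(1-\lambda)W\,I$. Finally, the left side of~\eqref{eq:excess} equals $\sum_{j,l}(g-g^B)_{jl}\Tr\xi_j^\dagger\xi_l$, with $\xi_j=(Z_j\otimes P_j)\rho_{RC}^{1/2}$.
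\end{proof}

At $\lambda=2/3$, the Hermitian choice $\alpha=\alpha'=1$ has $W=0$. For $\lambda>2/3$, Eq.~\eqref{eq:K} shows that $W$ cannot vanish for both $T_j$ and $T_j^\dagger$. We will therefore use different estimators for the two operator orderings.

\section{Results}
We first show that every polynomial family of estimators gives a bound on $\Qss$. We then choose the family, and finally turn to lossy registers.

\begin{prop}\label{prop:main}
Let $\alpha(\zeta)$ be a polynomial with real coefficients, and put $W(t)=W\big(\alpha(1-4it),\alpha(-1+4it)\big)$. Then
\begin{equation}\label{eq:integral}
\Qss(\lambda)\le\frac\pi{4\ln2}\int_{-\infty}^\infty W(t)\Big[\frac{1-\lambda}{\sinh^2\pi t}+\frac1{\cosh^2\pi t}\Big]dt .
\end{equation}
\end{prop}
\begin{proof}
By continuity we may take $\rho=\rho_{AFC}$ in~\eqref{eq:Qss} to have full rank. Put $R=AF$ and $\sigma=\rho_A\otimes\rho_{FC}$. The outputs on $RB$ and on $RE$ then have full rank, and the quantity in~\eqref{eq:Qss} equals $\Delta/(2\ln2)$, where
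\[
\Delta=D(\rho_{RB}\|\sigma_{RB})-D(\rho_{RE}\|\sigma_{RE}).
\]

\emph{Step 1: a variational formula.} For any full-rank states $\rho,\sigma$, Kosaki's formula~\cite{Kosaki} reads
\begin{equation}\label{eq:kosaki}
D(\rho\|\sigma)=\int_{-\infty}^\infty\Big[\frac1{1+e^x}-\min_Y\mathcal C_x(Y)\Big]dx,\qquad \mathcal C_x(Y)=\Tr\rho|I-Y|^2+e^{-x}\Tr\sigma|Y^\dagger|^2 .
\end{equation}
To verify it, take spectral decompositions $\rho=\sum_\mu\mu\Pi_\mu$ and $\sigma=\sum_\nu\nu\Pi'_\nu$, and minimize each block $\Pi'_\nu Y\Pi_\mu$ separately. The minimizer is
\begin{equation}\label{eq:Y}
Y(x)=\sum_{\mu,\nu}\frac{\Pi'_\nu\Pi_\mu}{1+e^{-x}\nu/\mu}.
\end{equation}
The minimum is $\sum_{\mu,\nu}\Tr(\Pi'_\nu\Pi_\mu)\,\mu\nu/(e^x\mu+\nu)$, and integration gives~\eqref{eq:kosaki}.

From now on $Y(x)$ is the minimizer for $\rho_{RB},\sigma_{RB}$. Any trial operators $T(x)$ on $RE$ satisfy
\begin{equation}\label{eq:trial}
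\Delta\le\int\big[\mathcal C^{E}_x(T(x))-\mathcal C^{B}_x(Y(x))\big]dx .
\end{equation}

\emph{Step 2: Fourier transforms.} We expand operators on $RB$ as $Y=\sum_{a=0}^3Y_a\otimes P_a$. By~\eqref{eq:Y}, $Y(x)=O(e^x)$ as $x\to-\infty$ and $I-Y(x)=O(e^{-x})$ as $x\to\infty$, and likewise for all derivatives. Hence $Y_j(x)$ and $Z_j(x)=e^{-x/2}Y_j(x)$ are Schwartz functions for $j=1,2,3$.

Let $\widehat f(t)=\int e^{-itx}f(x)dx$. The derivative of $1/(1+e^{-x})$ has transform $\pi t/\sinh\pi t$, and $e^{-x/2}/(1+e^{-x})$ has transform $\pi/\cosh\pi t$. Applying this to each term of~\eqref{eq:Y} gives
\[
\widehat Y_j(t)=\frac{\pi\,U_j(t)}{i\sinh\pi t},\qquad \widehat Z_j(t)=\frac{\pi\,U'_j(t)}{\cosh\pi t},
\]
where $U(t)=\sigma_{RB}^{-it}\rho_{RB}^{it}$ and $U'(t)=\sigma_{RB}^{-1/2-it}\rho_{RB}^{1/2+it}$.

Since $U$ is unitary, $\sum_a|U_a|^2=\frac12\Tr_B|U|^2=I_R$. Moreover $\Tr\sigma_{RB}|U'^\dagger|^2=1$ and $\sigma_{RB}\ge(1-\lambda)\sigma_R\otimes I/2$, so $\sum_a\Tr\sigma_R|U_a'^\dagger|^2\le1/(1-\lambda)$. Therefore
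\begin{equation}\label{eq:weights}
\sum_j\Tr\rho_R|\widehat Y_j(t)|^2\le\frac{\pi^2}{\sinh^2\pi t},\qquad
\sum_j\Tr\sigma_R|\widehat Z_j(t)^\dagger|^2\le\frac{\pi^2}{(1-\lambda)\cosh^2\pi t}.
\end{equation}
Neither bound depends on the dimension of $R$.

\emph{Step 3: the trial operators.} Write $T_j[\zeta]=T_j(\alpha(\zeta),\alpha(-\zeta))=\sum_r\zeta^rT_{j,r}$. This estimator is unbiased for every $\zeta$. Hence $V^\dagger T_{j,0}V=\lambda P_j$, and $V^\dagger T_{j,r}V=0$ for $r\ge1$. We choose
\[
T(x)=Y_0(x)\otimes I+T^\circ(x),\qquad T^\circ(x)=\sum_{j,r}\big[(1-4\partial_x)^rY_j\big](x)\otimes T_{j,r}.
\]
With $Y^\circ=\sum_{j=1}^3Y_j\otimes P_j$ we have $V^\dagger T^\circ V=V^\dagger Y^\circ V$. All terms of the integrand in~\eqref{eq:trial} that contain $Y_0$ or $I-Y_0$ therefore cancel. What remains is
\[
\big(\Tr\rho_{RE}|T^\circ|^2-\Tr\rho_{RB}|Y^\circ|^2\big)+e^{-x}\big(\Tr\sigma_{RE}|T^{\circ\dagger}|^2-\Tr\sigma_{RB}|Y^{\circ\dagger}|^2\big).
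\]

We apply Plancherel's theorem to each of the four terms. The transform of $T^\circ$ is $\sum_j\widehat Y_j\otimes T_j[1-4it]$. Since $e^{-x/2}(1-4\partial_x)e^{x/2}=-1-4\partial_x$, the transform of $e^{-x/2}T^\circ$ is $\sum_j\widehat Z_j\otimes T_j[-1-4it]$. As $\alpha$ has real coefficients,
\[
T_j[-1-4it]^\dagger=T_j[1-4it].
\]
So~\eqref{eq:excess} applies to both brackets with the same factor $W(t)$. Together with~\eqref{eq:weights}, this gives
\[
\Delta\le\frac1{2\pi}\int(1-\lambda)W(t)\Big[\frac{\pi^2}{\sinh^2\pi t}+\frac{\pi^2}{(1-\lambda)\cosh^2\pi t}\Big]dt .
\]
Dividing by $2\ln2$ proves the claim.
\end{proof}

\subsection{The bound near the no-cloning point}
The weight in~\eqref{eq:integral} decays as $e^{-2\pi|t|}$. Our main theorem follows by making $W(t)$ vanish on an interval of length proportional to $1/\sqrt\delta$.

\begin{theorem}\label{thm:main}
For every stabilizer state and all $n,k$,
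\[
k+S(\mathbf s_{\overline H\backslash A})-S(\mathbf s_{\overline H/A})\le n\Qss(\lambda).
\]
The same bound holds for the coherent information of every state in Lemma~\ref{lem:reduce}. Furthermore:

(a) For $0<h\le1/(2p_0)$, put
\[
b=\frac{K-4p_0\sqrt{1-h^2}-\sqrt{1-4p_0^2h^2}}{6p_0},\qquad L=\frac{\pi h}{2b}.
\]
Then
\begin{equation}\label{eq:closed}
\Qss(\lambda)\le\frac{8(1+3\lambda)}{\pi^2\ln2}\,b^2(1+L)e^{-L}\Big[1+\frac{1-\lambda}{(1-e^{-L})^2}\Big].
\end{equation}

(b) $\displaystyle\limsup_{\delta\downarrow0}\sqrt\delta\,\ln\Qss(\lambda)\le-\frac{3\sqrt6\,\pi^2}{28}$.
\end{theorem}
\begin{proof}
The first two statements are~\eqref{eq:source} and Lemma~\ref{lem:reduce}.

(a) By~\eqref{eq:K}, $b>0$. Take $\alpha(\zeta)=\sqrt{1-h^2}+b(1-\zeta)$. At $\zeta=1-4it$ we find
\[
\alpha=\sqrt{1-h^2}+4ibt,\qquad\beta=\sqrt{1-4p_0^2h^2}+8ip_0bt .
\]
Thus $|\alpha|^2-1=16b^2t^2-h^2$ and $|\beta|^2-1=4p_0^2(|\alpha|^2-1)$. Since $p_0\le1$,
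\[
W(t)=16(1+3\lambda)b^2\max\{0,t^2-t_0^2\},\qquad t_0=\frac h{4b}=\frac L{2\pi}.
\]
For $|t|\ge t_0$, the bracket in~\eqref{eq:integral} is at most $4e^{-2\pi|t|}$ times the bracket in~\eqref{eq:closed}. The claim follows from
\[
\int_{t_0}^\infty(t^2-t_0^2)e^{-2\pi t}dt=\frac{(1+L)e^{-L}}{4\pi^3}.
\]

(b) The equation $9f'=14+\frac{21}4f^2$ has the odd solution $\sqrt{8/3}\,\tan(7\sqrt6\,y/18)$, whose first pole is at $y_*=3\sqrt6\,\pi/14$. Fix $0<y_0<y_*$. If we increase the constant $14$ slightly, the odd solution still exists on $[-y_0,y_0]$. Approximating it together with its derivative, we obtain an odd real polynomial $f$ and a number $\theta>0$ with
\begin{equation}\label{eq:riccati}
9f'\ge14+\tfrac{21}4f^2+7\theta\quad\text{on }[-y_0,y_0].
\end{equation}
Let $r=f'-f^2/2-\theta$, which is even, and let $\varepsilon=\sqrt\delta$. The polynomial
\[
\alpha(\zeta)=1+i\varepsilon f(i\varepsilon\zeta)+\varepsilon^2r(i\varepsilon\zeta)
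\]
has real coefficients. At $\zeta=1-4it$ we have $i\varepsilon\zeta=y+i\varepsilon$, with $y=4\varepsilon t$. Also $p_0=3/4+O(\varepsilon^2)$, and $K-4p_0=1+7\varepsilon^2+O(\varepsilon^4)$ by~\eqref{eq:K}. Uniformly for $|y|\le y_0$, with $f,f',r$ evaluated at $y$, we obtain
\begin{align*}
\alpha(\pm\zeta)&=1\pm i\varepsilon f+\varepsilon^2(r\mp f')+O(\varepsilon^3),\\
\beta&=1+\tfrac32i\varepsilon f+\varepsilon^2\big(7-3r-\tfrac32f'\big)+O(\varepsilon^3).
\end{align*}
It follows that
\begin{align*}
|\alpha(\zeta)|^2-1&=-2\theta\varepsilon^2+O(\varepsilon^3),\\
|\beta|^2-1&=\varepsilon^2\big(14+\tfrac{21}4f^2-9f'+6\theta\big)+O(\varepsilon^3).
\end{align*}
By~\eqref{eq:riccati}, both are negative for small $\varepsilon$. Hence $W(t)=0$ for $|t|\le y_0/(4\varepsilon)$. For all $t$ and all small $\varepsilon$, $W(t)$ is bounded by one fixed polynomial in $|t|$. Proposition~\ref{prop:main} now gives $\Qss\le\varepsilon^{-O(1)}e^{-\pi y_0/(2\varepsilon)}$. We let $\varepsilon\to0$, and then $y_0\to y_*$.
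\end{proof}

The quantum capacity is the regularized coherent information~\cite{Devetak}, so it obeys the same bounds. In particular, a family of codes of rate $R$ can correct depolarizing noise only if
\[
\frac14-p\ge\frac{c^2-o(1)}{4\ln^2(1/R)}\qquad(R\to0),
\]
with $c$ as in~\eqref{eq:headline}. No-cloning requires only $1/4-p\ge R/4$.

\subsection{Lossy registers}
One might hope to refine the argument until it gives zero at some $p<1/4$. This is impossible for any bound that tolerates lossy registers.

\begin{theorem}\label{thm:lower}
There is a constant $c'$ with the following property. For every $\lambda\in(2/3,3/4]$, there is a pure state of a qubit $A$, a qubit $C$ and two registers $F,F'$ whose coherent information is at least $e^{-c'/\sqrt\delta}$ when $C$ is depolarized and $F,F'$ are lossy. Consequently $\Qss(\lambda)=\exp(-\Theta(1/\sqrt\delta))$ as $\delta\downarrow0$.
\end{theorem}
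\begin{proof}
See the Appendix.
\end{proof}

For small $\delta$ these states cannot be stabilizer states, as contraction and deletion show.

\begin{prop}\label{prop:stab}
Suppose that Bob's share of a stabilizer state consists of one depolarized qubit and any number of lossy registers of qubits. Then the coherent information equals $\kappa I_1$ for some $\kappa\in[0,1]$. In particular, it is not positive when $I_1\le0$.
\end{prop}
\begin{proof}
Let $T$ be the set of registers that arrive. By purity, and since $T$ and $T^c$ have the same distribution, the coherent information is the average of $\hat S(BT)-\hat S(ET)$. The input marginal $\rho_{TC}$ has stabilizer group $\overline H/(A\cup T^c)$. Deleting $T$ from it leaves a group of $2^{d(T)}$ Paulis on $C$. There are three cases.
\begin{itemize}
\item If $d(T)=0$, then $\rho_{TC}=\rho_T\otimes I/2$, and the entropy difference is $I_1$.
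\item If $d(T)=1$, take a stabilizer $P'\otimes P_j$ with $j\ne0$. Then $P'$ commutes with $\rho_{TC}$, and $C$ is pure on each eigenspace of $P'$. The difference is $0$.
\item If $d(T)=2$, then $C$ forms a Bell pair with a logical qubit of $T$, and the difference is $-I_1$.
\end{itemize}
So $\kappa$ is the average of $1-d(T)$. Stabilizers supported on $TC$ and on $T^cC$ overlap only on $C$, so their entries on $C$ commute. Hence $d(T)+d(T^c)\le2$, which gives $\kappa\in[0,1]$.
\end{proof}

\section{Explicit values}
The table evaluates the closed form~\eqref{eq:closed} by direct substitution, with the bounds rounded up. No simulation is involved, and $h$ has not been optimized.
\begin{center}
\begin{tabular}{ccccc|cc}
$p$&$\lambda$&$h$&$b$&$L$&Eq.~\eqref{eq:closed}&$1-4p$\\\hline
$0.240$&$0.680$&$0.25$&$0.10231$&$3.838$&$5.2\times10^{-3}$&$4\times10^{-2}$\\
$0.249$&$0.668$&$0.10$&$0.012105$&$12.976$&$2.3\times10^{-8}$&$4\times10^{-3}$
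\end{tabular}
\end{center}

Eq.~\eqref{eq:closed} by itself is useful only for $p$ above roughly $0.23$. Convexity carries the gain to lower noise. The function $\Qss$ is convex, and degradable extensions bound it from above~\cite{SSW,SS}. At high noise such bounds are continued by a chord to the point $(p,\Qss)=(1/4,0)$. That chord may now end at $(0.24,0.0052)$ instead. This is a strict improvement between the two endpoints whenever the old chord has slope steeper than $-0.52$. The no-cloning line has slope $-4$.

\section{Discussion}
We have bounded the difference of syndrome entropies in~\cite{GSKGT} over all stabilizer states. Per qubit, it decays at least as fast as a stretched exponential near $p=1/4$, and so does the quantum capacity. With lossy registers or symmetric side channels, the power $1/\sqrt\delta$ in the exponent is exact.

We have not determined whether the unassisted capacity vanishes somewhere below $p=1/4$, even for stabilizer codes. Proposition~\ref{prop:stab} does not settle this, since it concerns a single depolarized qubit. By Theorem~\ref{thm:lower}, a proof of vanishing for general states would have to fail in the presence of lossy registers. We also do not know the optimal constant in the exponent. Finally, Proposition~\ref{prop:main} accepts any real polynomial, and optimizing over higher degrees may widen the range in which it is useful.

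\appendix[Proof of Theorem~\ref{thm:lower}]
All constants below are positive and independent of $\lambda\in(2/3,3/4]$. The channel $\cN$ is either $\cD$ or $\cD^c$ and acts on $C$ only. We mark the two cases by superscripts $B$ and $E$.

For $\Omega>0$ and $s>0$, define
\begin{equation}\label{eq:Gs}
G_s(\Omega,X)=\max_Y\big\{2\operatorname{Re}\Tr X^\dagger Y-\Tr\Omega YY^\dagger-s\Tr\Omega Y^\dagger Y\big\},\qquad G=\int_0^\infty\frac{G_s\,ds}{1+s}.
\end{equation}
In an eigenbasis of $\Omega$, with eigenvalues $\mu_i$, we have $G_s=\sum_{i,j}|X_{ij}|^2/(\mu_i+s\mu_j)$. Hence $G=\sum_{i,j}|X_{ij}|^2\ln(\mu_i/\mu_j)/(\mu_i-\mu_j)$, which is the Hessian of the relative entropy~\cite{LR}. For traceless Hermitian $X$ with $\Omega+wX>0$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
D(\Omega+wX\|\Omega)=\int_0^w(w-w')\,G(\Omega+w'X,X)\,dw'.
\end{equation}
By~\eqref{eq:Gs}, $G_s$ is decreasing in $\Omega$ and homogeneous of degree $-1$ in $\Omega$.

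We first find an input for which Bob has the larger $G_s$ when $s$ is near $1$. We then use $F$ to suppress the other values of $s$.

\subsection{An advantage near $s=1$}
Let $M=\sum_{j=1}^3\bra j\otimes P_j$, which maps $\mathbb C^3\otimes C$ to $C$, and let $\omega=I+\frac43M^\dagger M$. Define
\[
q_s^{\cN}=\max_Y\big\{2\operatorname{Re}\Tr\cN(M)^\dagger Y-3\Tr\cN(I)YY^\dagger-s\Tr\cN(\omega)Y^\dagger Y\big\},\qquad z=\frac{s-1}{s+1}.
\]

\begin{lemma}\label{lem:gap}
There are constants $c_1,c_2,c_3$ such that, for all $s>0$,
\[
q_s^B-q_s^E\ge\frac{c_1\delta-c_2z^2}{1+s},\qquad 0\le q_s^B,q_s^E\le\frac{c_3}{1+s}.
\]
\end{lemma}
\begin{proof}
Let $SU(2)$ act on $\mathbb C^3$ as spin $1$, and on $E$ as spin $0\oplus1$. The objective is invariant and strictly concave, so its maximizer is invariant. It therefore has the form $\sum_j\bra j\otimes O_j$, where $(O_j)$ is a vector operator. On $B$, $O_j$ is a multiple of $P_j$. On $E$, it is a linear combination of $\ket0\bra j$, $\ket j\bra0$ and $J_j$. If $V^\dagger O_jV=0$ the objective is not positive, so we may take $O_j=yT_j(\alpha,\alpha')$ with $y\in\mathbb C$.

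We have $\omega=\sum_{j,l}(\delta_{jl}+\frac43)\ket j\bra l\otimes P_jP_l$, and the coefficient matrix has eigenvalues $5,1,1$. By Lemma~\ref{lem:est}, the objective is $12\lambda\operatorname{Re}y-2|y|^2\ell$, where
\[
\ell=s(5g_1+2g_2)+3(g_1'+2g_2').
\]
The primes refer to $T_j^\dagger$. That is, they replace $\alpha,\beta$ in~\eqref{eq:g} by $\alpha'$ and $\beta'=K-p_0(\alpha'+3\alpha)$. The maximum over $y$ is $18\lambda^2/\ell$, and
\[
\ell=3\lambda^2(5s+3)+(1-\lambda)\big[s(20p_0|\alpha|^2+2|\beta|^2)+12p_0|\alpha'|^2+6|\beta'|^2\big].
\]

Put $n_1=20p_0+2$ and $n_2=12p_0+6$. For Bob, the square bracket equals $n_1s+n_2$. For the environment we use the identity
\[
20p_0\alpha+2\beta+12p_0\alpha'+6\beta'=8K .
\]
By Cauchy--Schwarz, the square bracket is at least $64K^2s/(n_1+n_2s)$. Call the resulting values of $\ell$ respectively $\ell_B$ and $\ell_E$. Then $q^B_s=18\lambda^2/\ell_B$ and $q^E_s\le18\lambda^2/\ell_E$. Both $\ell_B$ and $\ell_E$ lie between constant multiples of $1+s$, and
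\[
\ell_E-\ell_B=(1-\lambda)\frac{\big[64K^2-(n_1+n_2)^2\big]s-n_1n_2(s-1)^2}{n_1+n_2s}.
\]
Since $n_1+n_2=8(4p_0+1)$, Eq.~\eqref{eq:K} shows that $64K^2-(n_1+n_2)^2$ lies between constant multiples of $\delta$. The lemma follows from $4s/(1+s)^2=1-z^2$.
\end{proof}

\subsection{A rational filter}
Let $m$ be odd, and let $\mathsf{Ch}_m$ be the Chebyshev polynomial of degree $m$. Let $a_1,\dots,a_{4m}$ be the numbers $\pm l/(4m)$ with $1\le l\le2m$. Define
\begin{equation}\label{eq:filter}
f(z)=\Big(\frac{\mathsf{Ch}_m(z)}{mz}\Big)^2\frac{(1-z^2)^m}{\prod_i(1-a_iz)}=\sum_{i=1}^{4m}\frac{\gamma_i}{1-a_iz}.
\end{equation}
The partial fraction expansion exists because the numerator $\mathsf N(z)=(\mathsf{Ch}_m(z)/mz)^2(1-z^2)^m$ is a polynomial of degree $4m-2$.

On $[-1,1]$ we have $|\mathsf{Ch}_m(z)|=|\sin(m\arcsin z)|$ and $(1-z^2)^m\le(1-z^2/4)^{2m}\le\prod_i(1-a_iz)\le1$. Thus $0\le f(z)\le\min\{1,(mz)^{-2}\}$, and $f(z)\ge3/\pi^2$ for $|z|\le1/(2m)$. It follows that
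\begin{equation}\label{eq:moments}
\int_{-1}^1(1+z)^2f^2\,dz\ge\frac{c_4}m,\qquad\int_{-1}^1(1+z)^2f^2z^2\,dz\le\frac{c_5}{m^3}.
\end{equation}

The coefficients are $\gamma_i=a_i^{4m-1}\mathsf N(1/a_i)/\prod_{l\ne i}(a_i-a_l)$. The numerator has modulus at most $4^m$, since $|\mathsf{Ch}_m(z)|\le(2|z|)^m$ for real $|z|\ge1$. The denominator has modulus at least $((2m)!)^2/(4m)^{4m}\ge(2e)^{-4m}$. Hence $|\gamma_i|\le e^{O(m)}$.

\subsection{Building the filter into a state}
Let $F=\mathbb C^3\oplus\mathbb C^{4m+1}$, where the second summand has basis $\ket0,\dots,\ket{4m}$. Put $\tau_i=(1-a_i)/(1+a_i)\in[1/3,3]$. For $0<\varepsilon\le1$, define
\[
\tau=3\operatorname{diag}(1,\tau_1,\dots,\tau_{4m}),\qquad x=\sum_{i\ge1}(\ket0\bra i+\ket i\bra0),\qquad\ket v=3\varepsilon\sum_{i\ge1}(1+\tau_i)\gamma_i\ket i .
\]
On $F\otimes C$ let
\[
\Omega=\begin{pmatrix}\omega&\bra v\otimes M^\dagger\\ \ket v\otimes M&\tau\otimes I\end{pmatrix},\qquad X=\begin{pmatrix}0&0\\0&x\otimes I\end{pmatrix}.
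\]
The block-diagonal part $\Omega_0$ of $\Omega$ satisfies $\Omega_0\ge I$. Hence
\begin{equation}\label{eq:sandwich}
(1-\theta)\Omega_0\le\Omega\le(1+\theta)\Omega_0,\qquad\theta=\sqrt3\,\|v\|\le\varepsilon e^{O(m)}.
\end{equation}
We will choose $\varepsilon$ so that $\theta\le1/2$.

The solution of $\tau y_s+sy_s\tau=x$ is
\[
y_s=\frac13\sum_{i\ge1}\Big(\frac{\ket0\bra i}{1+s\tau_i}+\frac{\ket i\bra0}{\tau_i+s}\Big).
\]
Let $Y_s=0\oplus y_s$, which acts on $F$ only. Shifting $Y$ to $Y+Y_s$ in~\eqref{eq:Gs} gives
\begin{equation}\label{eq:shift}
G_s(\cN(\Omega),\cN(X))=2\Tr xy_s+G_s(\cN(\Omega),\cN(X_s)),\qquad X_s=X-\Omega Y_s-sY_s\Omega .
\end{equation}
The first term is the same for both channels. The diagonal blocks of $X_s$ vanish. Its off-diagonal blocks are $-\varphi(s)\ket0\otimes M$ and $-\varphi(1/s)\bra0\otimes M^\dagger$, where by~\eqref{eq:filter}
\[
\varphi(s)=\varepsilon\sum_i\frac{(1+\tau_i)\gamma_i\,s}{1+s\tau_i}=\varepsilon(1+z)f(z).
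\]
With $\Omega_0$ in place of $\Omega$ the two blocks decouple, and
\[
G_s(\cN(\Omega_0),\cN(X_s))=\varphi(s)^2q^\cN_s+s^{-1}\varphi(1/s)^2q^\cN_{1/s}.
\]
The two terms have equal integrals against $ds/(1+s)$.

Write $G^\cN=G(\cN(\Omega),\cN(X))$. We combine~\eqref{eq:sandwich}, \eqref{eq:shift} and Lemma~\ref{lem:gap} with $dz=2\,ds/(1+s)^2$ to get
\begin{align*}
\Gamma:=G^B-G^E&\ge2\int_0^\infty\varphi(s)^2\Big[\frac{q_s^B}{1+\theta}-\frac{q_s^E}{1-\theta}\Big]\frac{ds}{1+s}\\
&\ge\varepsilon^2\int_{-1}^1(1+z)^2f^2\,\big(c_1\delta-c_2z^2-3c_3\theta\big)\,dz .
\end{align*}
Let $m$ be the least odd integer with $c_2c_5/(c_4m^2)\le c_1\delta/3$, so that $m=\Theta(1/\sqrt\delta)$. Take $\varepsilon=e^{-c_6m}$, with $c_6$ large enough that $\theta\le1/2$ and $3c_3\theta\le c_1\delta/3$. Then~\eqref{eq:moments} gives
\[
\Gamma\ge\frac{c_1c_4\,\delta\,\varepsilon^2}{3m}\ge e^{-O(m)}.
\]
The same formulas show that $G^B,G^E=O(m)$.

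\subsection{From the Hessian to the coherent information}
We have $\Omega\ge I/2$, $\|X\|=2\sqrt m$ and $\Tr_FX=0$. For $w>0$ with $\eta=4w\sqrt m\le1/2$, define the state
\[
\rho_{AFC}=\frac1{2\Tr\Omega}\sum_\pm\ket\pm\bra\pm_A\otimes(\Omega\pm wX).
\]
For $|w'|\le w$, the operator $\Omega+w'X$ lies between $(1-\eta)\Omega$ and $(1+\eta)\Omega$. Eq.~\eqref{eq:taylor} therefore gives
\[
\Lambda:=I(A;BF)-I(A;EF)\ge\frac{w^2}{2\ln2\,\Tr\Omega}\Big[\frac{G^B}{1+\eta}-\frac{G^E}{1-\eta}\Big]\ge\frac{w^2\,\big(\Gamma-O(wm^{3/2})\big)}{2\ln2\,\Tr\Omega}.
\]
We take $w$ to be a small constant times $\Gamma/m^{3/2}$. Since $\Tr\Omega=O(m)$, we obtain $\Lambda\ge e^{-O(m)}$.

Finally, let $F'$ purify $\rho_{AFC}$. As in Lemma~\ref{lem:reduce}, now with equality by purity, the coherent information is
\[
\frac18\sum_{T\subseteq\{F,F'\}}\big[I(A;BT)-I(A;ET)\big].
\]
Purity also gives $I(A;BT)+I(A;ET^c)=2\hat S(\rho_A)$ for every $T$, so the terms for $T$ and $T^c$ are equal. The term for $T=\emptyset$ vanishes, because $\Tr_FX=0$ makes $A$ and $C$ independent. The coherent information is therefore $\Lambda/4\ge e^{-O(1/\sqrt\delta)}$. The statement about $\Qss$ follows from Lemma~\ref{lem:reduce} and Theorem~\ref{thm:main}(b).\hfill$\square$

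\end{document}
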